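\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}
\title[A Short Proof of the Variable Coefficient Wolff Estimate]{A Short Proof of the $L^3$ Estimate for the Variable Coefficient Wolff Circular Maximal Function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 2010, Zahl extended Wolff's $L^3$ estimate for the circular maximal function to the curves $\{\Phi(x,\cdot)=r\}$, where $\Phi$ is an algebraic function with cinematic curvature. We give a short, self-contained proof of this theorem, and reduce the loss from $\delta^{-\epsilon}$ to $(\log 1/\delta)^{7/3}$. Tangencies are counted by one application of the polynomial ham sandwich theorem, and the maximal estimate then follows from random sampling and Cauchy--Schwarz. There is no cell decomposition and no induction. The argument also recovers the known estimate for smooth $\Phi$.
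\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
Let $\Phi$ be a smooth real function on a neighborhood of $(a,b)\in\RR^2\times\RR^2$. Write $\Gamma(x,r)=\{y\colon\Phi(x,y)=r\}$, and let $\Gamma^\delta(x,r)$ be the $\delta$--neighborhood of this set. The variable coefficient Wolff maximal function is
\begin{equation*}
M^\delta_\Phi f(r)=\sup_{x\in U_1}\frac{1}{|\Gamma^\delta(x,r)|}\int_{\Gamma^\delta(x,r)}|f|,
\end{equation*}
where $U_1$ is a small neighborhood of $a$, and an average over the empty set is $0$. We always assume Sogge's \emph{cinematic curvature} condition \cite{Sogge}:
\begin{equation}\label{cinematic}
\nabla_y\Phi(a,b)\neq0,\qquad
\det\nabla_x\begin{bmatrix}e\cdot\nabla_y\Phi\\[2pt]
e\cdot\nabla_y\big(\frac{e\cdot\nabla_y\Phi}{|\nabla_y\Phi|}\big)\end{bmatrix}(a,b)\neq0,
\end{equation}
with $e$ a fixed unit vector perpendicular to $\nabla_y\Phi(a,b)$. The estimate of interest is
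\begin{equation}\label{epsBound}
\norm{M^\delta_\Phi f}_{L^3([1/2,1])}\leq C_\epsilon\delta^{-\epsilon}\norm{f}_{L^3(\RR^2)}\quad\text{for every }\epsilon>0,
\end{equation}
for $f$ supported near $b$. Only small $\delta$ is at issue, since H\"older's inequality gives $M^\delta_\Phi f\leq\delta^{-2/3}\norm f_3$ for every $\delta>0$.

Wolff \cite{Wolff97} proved \eqref{epsBound} for circles, that is, for $\Phi(x,y)=|x-y|$. Kolasa and Wolff \cite{KW} obtained $L^p$ estimates for general $\Phi$ in the range $p<8/3$. Zahl proved \eqref{epsBound} for algebraic $\Phi$ in \cite{ZahlAlg}, and then for smooth $\Phi$ in \cite{ZahlSmooth}. Two further proofs, both of more general results, are due to Pramanik, Yang and Zahl \cite{PYZ} and to Zahl \cite{ZahlCurves}.

Each of the last four proofs has two substantial parts. The first is a bound with exponent $3/2$ for the number of approximate tangencies among the curves. In \cite{ZahlAlg,ZahlSmooth}, which follow \cite{Wolff00}, it comes from a quantitative Apollonius lemma, a cell decomposition and an induction. In \cite{PYZ} it comes from the Marcus--Tardos theorem on lenses \cite{MT}, applied to a carefully perturbed family. In \cite{ZahlCurves} it comes from inductive polynomial partitioning, a structure theorem for thin semi-algebraic sets, and Gr\"onwall's inequality. The second part converts the tangency bound into a maximal estimate. This is done by induction on scales, as in Schlag's paper \cite{Schlag}, or by the multi-scale pigeonholing of \cite{PYZ}.

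\subsection{New Results}
We replace each of the two parts by a direct argument of one or two pages. The outcome is the main theorem of \cite{ZahlAlg} with a smaller loss. We call $\Phi$ \emph{algebraic} if it is smooth and its graph is semi-algebraic.

\begin{theorem}\label{main}
Let $\Phi$ be algebraic and satisfy \eqref{cinematic}. If $U_1$ and $V$ are small enough neighborhoods of $a$ and $b$, then for all $0<\delta<1/2$ and all $f$ supported in $V$,
\begin{equation}\label{logBound}
\norm{M^\delta_\Phi f}_{L^3([1/2,1])}\leq C_\Phi(\log1/\delta)^{7/3}\norm{f}_{L^3(\RR^2)}.
\end{equation}
In particular, \eqref{epsBound} holds.
\end{theorem}

\begin{remark}
Beyond calculus, the proof uses the Borsuk--Ulam theorem, B\'ezout's theorem in the plane, and the analyticity of smooth algebraic functions. It uses no earlier result on tangencies or on maximal functions.
\end{remark}

\begin{remark}
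We do not know of an earlier bound with a logarithmic loss, even for circles. Some loss is necessary for circles, because a null set can contain a circle of every radius. We do not claim that the exponent $7/3$ is optimal.
\end{remark}

\subsection{Proof Sketch}
Write the curves as graphs of functions $g$, and lift them to the space curves $(t,g(t),g'(t))$. Suppose that $n$ curves have $T$ approximate tangencies of a given scale, no two of which use the same arc. Attach a short tube in $\RR^3$ to each tangency, and bisect all the tubes with one polynomial $P$ of degree about $T^{1/3}$.

Two tangent curves have different curvatures. Because of this, any two points of their tube are joined by a path that runs alternately along translates of the two lifts and switches four times. Since $P$ changes sign in the tube, it must vanish near the tube on a fixed proportion of the translates of one of the two lifts. On the other hand, almost every translate of a lift contains only $O(T^{1/3})$ zeros of $P$. Hence $T\lesssim nT^{1/3}$, that is, $T\lesssim n^{3/2}$.

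To pass to the maximal function, we charge each intersection of two thickened curves to one of the two, by a greedy rule. Random sampling controls the charges, and Cauchy--Schwarz along each curve finishes the proof.

Several of these ideas come from earlier work. Ellenberg, Solymosi and Zahl \cite{ESZ} used the lift to count exact tangencies. The closest predecessor of our argument is \cite{ZahlCurves}, which applies polynomial partitioning to the lifts to count approximate tangencies. Bisecting every box with one polynomial, and counting its zeros on translates of the axis of a tube, is Guth's method from \cite{Guth}. The step that makes this method work for tangencies is the switching path, which can be viewed as an elementary substitute for the isoperimetric inequality in the Heisenberg group \cite{Pansu}. The sampling argument is that of Clarkson and Shor \cite{CS}; sampling also appears in \cite{Wolff00}. Sorting pairs of curves by distance and angle, with an $L^2$ estimate in the style of C\'ordoba \cite{Cordoba} at the fine scale, is as in \cite{PYZ}. The graphs in Section \ref{countSec} resemble the curve--slab graphs with which Chan and Zheng \cite{CZ} count lenses.

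\section{Definitions and Initial Reductions}\label{redSec}
We write $X\lesssim Y$ for $X\leq CY$, and $X\sim Y$ for $X\lesssim Y\lesssim X$. In statements about $\Phi$ the constant depends only on $\Phi$. In statements about admissible families, defined next, it depends only on $K$. For $w\in C^2([-2,2])$, put
\begin{equation*}
[w](t)=\max\big(|w(t)|,|w'(t)|,|w''(t)|\big),\qquad\norm w=\max_{|t|\leq2}\,[w](t).
\end{equation*}

\begin{definition}\label{admissible}
Let $0<\delta<1/2$ and $K,d\geq1$. A family $\{g_j\}_{j\in J}\subset C^2([-2,2])$, indexed by a finite set $J\subset\ZZ$, is \emph{$(\delta,K,d)$--admissible} if the following hold for all $i,j\in J$.
\begin{enumerate}[label=(\roman*),ref=(\roman*)]
\item\label{sep} $K^{-1}\delta|i-j|\leq\norm{g_i-g_j}\leq K$.
\item\label{curv} $[g_i-g_j](t)\geq K^{-1}\norm{g_i-g_j}$ for all $t\in[-2,2]$.
\item\label{zeros} If $P$ is a polynomial on $\RR^3$ of degree at most $D$, then $P(t,g_j(t),g_j'(t))$ either vanishes identically or has at most $dD$ zeros in $[-2,2]$.
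\end{enumerate}
The \emph{strips} of the family are the sets $S_j=\{(t,s)\colon|t|\leq1,\ |s-g_j(t)|\leq K\delta\}$.
\end{definition}

We shall deduce Theorem \ref{main} from the following estimate.

\begin{proposition}\label{stripProp}
The strips of a $(\delta,K,d)$--admissible family satisfy
\begin{equation*}
\int\Big(\sum_{j\in J}\chi_{S_j}\Big)^{3/2}\lesssim d^{3/2}(\log1/\delta)^3\,\delta\,\#J.
\end{equation*}
\end{proposition}

First we write the curves $\Gamma(x,r)$ as graphs. After a rigid motion of the plane of $y=(t,s)$, we have $b=0$, $e=(1,0)$, $\Phi_t(a,0)=0$ and $\Phi_s(a,0)>0$. The implicit function theorem gives $\alpha,\beta>0$ and a closed ball $\Omega\subset\RR^3$ centered at $(a,\Phi(a,0))$ with the following property. For $z=(x,r)\in\Omega$, the part of $\Gamma(z)$ in $[-2\alpha,2\alpha]\times[-\beta,\beta]$ is the graph of a function $g_z$ on $[-2\alpha,2\alpha]$, and $g_z(t)$ is smooth in $(z,t)$. We may assume that $\Phi_s>0$ on these graphs. By Lemma \ref{jetLemma} below, we can shrink $\Omega$ and $\alpha$ so that
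\begin{equation}\label{jets}
[g_z-g_{z'}](t)\sim|z-z'|\qquad\text{for }z,z'\in\Omega,\ |t|\leq2\alpha.
\end{equation}
Having done so, we dilate the $y$--plane to make $\alpha=1$. This affects only constants. By Lemma \ref{bezoutLemma} below, if $\Phi$ is algebraic then every $g_z$ satisfies \ref{zeros} with $d\lesssim1$.

\begin{proof}[Proof of Theorem \ref{main} from Proposition \ref{stripProp}]
Take $U_1\subset B(a,\delta_0)$ and $V\subset B(0,\delta_0)$, where $\delta_0$ is a small constant. We may assume that $\delta<\delta_0$. Suppose that $x\in U_1$ and that $\Gamma^\delta(x,r)$ meets $V$. Then $r=\Phi(x,y)$ for some $|y|\leq2\delta_0$, so $z=(x,r)\in\Omega$. It follows that $|\Gamma^\delta(z)|\gtrsim\delta$, and that the points $(t,s)$ of $\Gamma^\delta(z)\cap V$ satisfy $|t|\leq1$ and $|s-g_z(t)|\lesssim\delta$.

Let $m_j$ be the supremum of $M^\delta_\Phi f$ on $[j\delta,(j+1)\delta)$. There are $O(1/\delta)$ indices with $m_j\neq0$. For each of them we can choose $z_j=(x_j,r_j)\in\Omega$, with $r_j$ in that interval, such that
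\begin{equation*}
\delta m_j\lesssim\int_{S_j}|f|.
\end{equation*}
Here $S_j$ is the strip of $g_j=g_{z_j}$, and $K$ is a large constant depending on $\Phi$.

We treat even and odd indices separately, so that $|r_i-r_j|\geq\delta|i-j|/2$. By \eqref{jets}, any set $J$ of $n$ such indices gives an admissible family. H\"older's inequality and Proposition \ref{stripProp} yield
\begin{equation*}
\delta\sum_{j\in J}m_j\lesssim d(\log1/\delta)^2(\delta n)^{2/3}\norm f_3.
\end{equation*}
Thus the $n$th largest of the $m_j$ is $\lesssim d(\log1/\delta)^2(\delta n)^{-1/3}\norm f_3$. Cubing and summing over $n\lesssim1/\delta$, we get
\begin{equation}\label{withD}
\norm{M^\delta_\Phi f}_3^3\leq\delta\sum_jm_j^3\lesssim d^3(\log1/\delta)^7\norm f_3^3.
\end{equation}
Since $d\lesssim1$, this is \eqref{logBound}.
\end{proof}

\section{Algebraic Considerations}
The next lemma is the only place where we need $\Phi$ to be algebraic.

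\begin{lemma}\label{bezoutLemma}
If $\Phi$ is algebraic, then the functions $g_z$, $z\in\Omega$, satisfy \ref{zeros} with $d$ depending only on $\Phi$.
\end{lemma}
\begin{proof}
A smooth semi-algebraic function is real analytic \cite[\S8.1]{BCR}, so $g=g_z$ is analytic. In particular, if a product of polynomials vanishes on the graph of $g$, then so does one of the factors.

Membership in the graph of $\Phi$ is determined by the signs of finitely many polynomials $Q_i(x,y,r)$, of degree at most $k$, say. Fix $z=(x,r)$ and discard those $Q_i(x,\cdot,r)$ that are identically zero. The product of the others vanishes on the graph of $g$, since otherwise $\Phi(x,\cdot)$ would equal $r$ on a neighborhood of a point of that graph. So some nonzero polynomial $q(t,s)$ of degree at most $k$ vanishes on the graph. Choose one of least degree. Then $q$ is irreducible. It depends on $s$, so by minimality $q_s$ does not vanish identically on the graph.

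On the graph we have $q_t+g'q_s=0$. Hence the polynomial
\begin{equation*}
R(t,s)=q_s^D\,P(t,s,-q_t/q_s),
\end{equation*}
whose degree is at most $kD$, equals $q_s^DP(t,g,g')$ there. If $P(t,g,g')\not\equiv0$, then $q$ does not divide $R$. By B\'ezout's theorem, $q$ and $R$ then have at most $k^2D$ common zeros. We may take $d=k^2$.
\end{proof}

We also need the polynomial ham sandwich theorem of Stone and Tukey \cite{ST}.

\begin{lemma}\label{ham}
Let $O_1,\ldots,O_T\subset\RR^3$ be bounded measurable sets. There is a nonzero polynomial $P$ of degree at most $2T^{1/3}$ such that, for every $k$,
\begin{equation*}
|O_k\cap\{P>0\}|=|O_k\cap\{P<0\}|=\tfrac12|O_k|.
\end{equation*}
\end{lemma}
\begin{proof}
The polynomials of degree at most $2T^{1/3}$ form a space of dimension greater than $T$. Since the zero set of a nonzero polynomial is null, the odd map $P\mapsto(\int_{O_k}\operatorname{sgn}P)_{k=1}^T$ is continuous on the unit sphere of that space. It has a zero by the Borsuk--Ulam theorem.
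\end{proof}

\section{Consequences of Cinematic Curvature}
The first consequence is well known (see \cite{KW,PYZ}), and we include the computation for completeness.

\begin{lemma}\label{jetLemma}
Let $\Phi$ be smooth and satisfy \eqref{cinematic}. Then \eqref{jets} holds when $\Omega$ and $\alpha$ are small enough.
\end{lemma}
\begin{proof}
Put $N=\Phi_t/|\nabla_y\Phi|$ and $F=-\Phi_t/\Phi_s=-N(1-N^2)^{-1/2}$. Along the graph of $g_z$ we have $g_z'=F$ and $g_z''=F_t+FF_s$. We use $(x,s)$ as coordinates for $z$, by means of $r=\Phi(x,(0,s))$. The map $z\mapsto(g_z,g_z',g_z'')(0)$ then becomes $(x,s)\mapsto(s,F,F_t+FF_s)$. At $(a,0)$ the functions $\Phi_t$, $N$ and $F$ vanish, and so
\begin{equation*}
\nabla_xF=-\frac{\nabla_x\Phi_t}{|\nabla_y\Phi|},\qquad\nabla_x(F_t+FF_s)=-\nabla_xN_t+F_s\nabla_xF
\end{equation*}
at that point. The Jacobian there is thus $\pm|\nabla_y\Phi|^{-1}\det(\nabla_x\Phi_t,\nabla_xN_t)$, which is nonzero by \eqref{cinematic}.

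For small $\Omega$ and $\alpha$, the $z$--derivative of $(g_z,g_z',g_z'')(t)$ therefore stays as close as we like to one invertible matrix. Integrating it along the segment from $z'$ to $z$ gives \eqref{jets}.
\end{proof}

From now until the end of Section \ref{countSec}, $\{g_j\}_{j\in J}$ is a $(\delta,K,d)$--admissible family. For $\ell\in2^{\ZZ}$, let $\II_\ell$ be the set of intervals $[k\ell,(k+1)\ell)$, $k\in\ZZ$, that meet $[-1,1]$. For $I\in\II_\ell$, let $I^*$ be the closed $6K\ell$--neighborhood of $I$.

\begin{definition}
Let $\tau>0$ and $I\in\II_\ell$. We say that $g_i$ and $g_j$ are \emph{$(\tau,I)$--tangent} if $w=g_i-g_j$ satisfies $\tau/2<\norm w\leq\tau$, and
\begin{equation*}
|w(t_0)|\leq\tau\ell^2,\qquad|w'(t_0)|\leq\tau\ell\qquad\text{for some }t_0\in I\cap[-1,1].
\end{equation*}
\end{definition}

With $\tau$ and $\ell$ fixed, we rescale height and slope by setting
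\begin{equation*}
\zeta_j(t)=\Big(\frac{g_j(t)}{\tau\ell^2},\frac{g_j'(t)}{\tau\ell}\Big)\in\RR^2.
\end{equation*}
Near a tangency, $\zeta_i-\zeta_j$ traces a curve shaped like a parabola. We show that every short vector is a sum of two of its chords.

\begin{lemma}\label{chordLemma}
Suppose that $g_i$ and $g_j$ are $(\tau,I)$--tangent and that $\ell\leq(16K^2)^{-1}$. Then $I^*\subset[-2,2]$, and $\zeta=\zeta_i-\zeta_j$ maps $I^*$ into $[-64K^2,64K^2]^2$. Moreover, every $u\in[-1,1]^2$ can be written as
\begin{equation}\label{twoChords}
u=\zeta(t_1)-\zeta(t_2)+\zeta(t_3)-\zeta(t_4),\qquad t_1,\ldots,t_4\in I^*.
\end{equation}
\end{lemma}
\begin{proof}
All points of $I^*$ are within $7K\ell<1$ of $t_0$. Since $|w''|\leq\tau$, on $I^*$ we have $|w'|\leq8K\tau\ell$ and $|w|\leq64K^2\tau\ell^2$. This proves the first two claims. Both bounds are at most $\tau/(2K)$, so \ref{curv} forces $|w''|>\tau/(2K)$ on $I^*$. Exchanging $i$ and $j$ if necessary, we assume that $w''>0$ there.

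Let $W(\sigma)=w(t_0+\ell\sigma)/(\tau\ell^2)$ for $|\sigma|\leq6K$. Then $\zeta(t_0+\ell\sigma)=(W(\sigma),W'(\sigma))$, and
\begin{equation*}
|W'(0)|\leq1,\qquad(2K)^{-1}\leq W''\leq1.
\end{equation*}
So $W'(\sigma_0)=0$ for some $|\sigma_0|\leq2K$, and $W(\sigma_0\pm4K)\geq W(\sigma_0)+4K$. For $0\leq h\leq4K$, the equation $W=W(\sigma_0)+h$ therefore has solutions $\sigma_-(h)\leq\sigma_0\leq\sigma_+(h)$, which depend continuously on $h$. Integrating $((W')^2)'=2W''W'$ from $\sigma_0$ gives
\begin{equation*}
h/K\leq W'(\sigma_\pm(h))^2\leq2h.
\end{equation*}

The chord of $(W,W')$ from $\sigma_-(h)$ to $\sigma_+(h)$ has first coordinate $0$. Its second coordinate is $0$ when $h=0$, and at least $4$ when $h=4K$. Chords may be reversed, so every vector $(0,p)$ with $|p|\leq4$ is a chord. Next, the chord between $\sigma_0$ and $\sigma_+(|u_1|)$, suitably directed, is $(u_1,p')$ with $|p'|\leq\sqrt2$. Adding the chord $(0,u_2-p')$ to it gives $u$.
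\end{proof}

\section{Counting Tangencies between Curves}\label{countSec}
In the next two lemmas, $\tau$ and $\ell$ are fixed. For $A\subset J$ and $I\in\II_\ell$, let $G_I(A)$ be the graph on $A$ in which $i$ and $j$ are adjacent when $g_i$ and $g_j$ are $(\tau,I)$--tangent. We write $\#H$ for the number of edges of a graph $H$. A \emph{matching} is a set of edges no two of which share a vertex.

\begin{lemma}\label{matchingLemma}
For each $I\in\II_\ell$, let $H_I$ be a matching in $G_I(A)$. Then
\begin{equation*}
\sum_{I\in\II_\ell}\#H_I\lesssim(d\,\#A)^{3/2}.
\end{equation*}
\end{lemma}
\begin{proof}
Call the sum $T$. If $\ell>(16K^2)^{-1}$, then $\#\II_\ell\lesssim1$ and $T\lesssim\#A$. So we may assume that Lemma \ref{chordLemma} applies, and that $T\geq1$. For $v\in\RR^2$, define the translated lift
\begin{equation*}
\gamma_{j,v}(t)=(t,\zeta_j(t)+v)\in\RR^3.
\end{equation*}
For each $j$, the map $(t,v)\mapsto\gamma_{j,v}(t)$ is injective and preserves measure. To each $I$ and each edge $\{i,j\}\in H_I$, with $i<j$, we attach the tube
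\begin{equation*}
\{\gamma_{i,v}(t)\colon t\in I^*,\ v\in[0,1]^2\}.
\end{equation*}
By Lemma \ref{ham}, a nonzero polynomial $P$ of degree at most $2T^{1/3}$ bisects all $T$ tubes. Put
\begin{equation*}
X(j,I)=\big\{v\in[-200K^2,200K^2]^2\colon P\text{ has a zero on }\gamma_{j,v}(I^*)\big\}.
\end{equation*}
We estimate the areas of these sets from above and from below.

Fix $j$. The zero set of $P$ is null, so for almost every $v$ the function $P\circ\gamma_{j,v}$ is not identically zero. By \ref{zeros} it then has at most $2dT^{1/3}$ zeros, and each of them lies in $O(1)$ of the intervals $I^*$. Integrating in $v$ gives
\begin{equation}\label{upper}
\sum_{I\in\II_\ell}|X(j,I)|\lesssim dT^{1/3}.
\end{equation}

Now fix $\{i,j\}\in H_I$ with $i<j$. Let $Y_\pm$ be the set of $v\in[0,1]^2$ for which $\pm P$ is positive somewhere on $\gamma_{i,v}(I^*)$. Since $P$ bisects the tube, $|Y_\pm|\geq1/2$. Thus
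\begin{equation*}
\int_{[-1,1]^2}|Y_+\cap(Y_--u)|\,du=|Y_+|\,|Y_-|\geq\tfrac14,
\end{equation*}
and we can fix $u\in[-1,1]^2$ for which $Y=Y_+\cap(Y_--u)$ has area at least $1/16$. Write $u$ in the form \eqref{twoChords}. For $v\in Y$, set
\begin{equation*}
v_1=v+\zeta(t_1),\qquad v_2=v_1-\zeta(t_2),\qquad v_3=v_2+\zeta(t_3),
\end{equation*}
so that $v_3-\zeta(t_4)=v+u$. All these vectors lie in $[-200K^2,200K^2]^2$. Consider the five arcs
\begin{equation*}
\gamma_{i,v}(I^*),\quad\gamma_{j,v_1}(I^*),\quad\gamma_{i,v_2}(I^*),\quad\gamma_{j,v_3}(I^*),\quad\gamma_{i,v+u}(I^*).
\end{equation*}
Because $\zeta=\zeta_i-\zeta_j$, consecutive arcs meet, at $t=t_1,t_2,t_3,t_4$ respectively. So their union is connected. The polynomial $P$ is positive somewhere on the first arc and negative somewhere on the last, and hence has a zero on one of the five. The differences $v_k-v$ do not depend on $v$, so $Y$ is covered by three translates of $X(i,I)$ and two translates of $X(j,I)$. Therefore
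\begin{equation}\label{lower}
|X(i,I)|+|X(j,I)|\geq\tfrac1{48}.
\end{equation}

Sum \eqref{lower} over all $T$ edges. Since each $H_I$ is a matching, no pair $(j,I)$ occurs twice. By \eqref{upper} we obtain $T\lesssim\#A\cdot dT^{1/3}$, which proves the lemma.
\end{proof}

We now pass from matchings to the full graphs.

\begin{lemma}\label{orientLemma}
Let $B\subset J$ have $n\geq1$ elements. The edges of the graphs $G_I(B)$ can be oriented so that the out-degrees $\deg^+_I(i)$ satisfy
\begin{equation*}
\sum_{I\in\II_\ell}\sum_{i\in B}\deg_I^+(i)^{1/2}\lesssim(dn)^{3/2}\log(2n).
\end{equation*}
\end{lemma}
\begin{proof}
In each graph, repeatedly choose a vertex of largest degree in the graph that remains, orient its remaining edges away from it, and delete it. The out-degrees of the successive vertices are non-increasing.

Let $1\leq m\leq2n$, and let $H_I$ be the subgraph of $G_I(B)$ induced by the vertices with $\deg^+_I(i)\leq m$. This is the graph that remains just before the first such vertex is deleted. So all its degrees are at most $m$, and $\#H_I$ is the sum of $\deg_I^+(i)$ over its vertices.

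Form a random set $A\subset B$ by keeping each element independently with probability $p=1/(4m)$. Say that an edge of $H_I$ \emph{survives} if both its endpoints are in $A$ and none of their other neighbors in $H_I$ is. This has probability at least $p^2(1-2mp)=p^2/2$. The surviving edges of $H_I$ form a matching in $G_I(A)$. Also $pn\geq1/8$, so $\mathbb E[(\#A)^2]\leq(pn)^2+pn\leq9(pn)^2$. By Lemma \ref{matchingLemma} and H\"older's inequality,
\begin{equation*}
p^2\sum_I\#H_I\lesssim d^{3/2}\,\mathbb E\big[(\#A)^{3/2}\big]\lesssim(dpn)^{3/2}.
\end{equation*}
It follows that
\begin{equation*}
\sum_I\ \sum_{i\colon m/2<\deg_I^+(i)\leq m}\deg_I^+(i)^{1/2}\leq(2/m)^{1/2}\sum_I\#H_I\lesssim(dn)^{3/2}.
\end{equation*}
Now sum over the powers of two $m$ in $[1,2n]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stripProp}]
Let $i\neq j$ and $w=g_i-g_j$. We give each point $(t,s)\in S_i\cap S_j$ a label $(\tau,I)$, as follows. Choose $\tau\in2^{\ZZ}$ with $\tau/2<\norm w\leq\tau$. Let $\ell\in2^{\ZZ}$ be the least number with
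\begin{equation*}
2K\delta\leq\tau\ell^2\qquad\text{and}\qquad|w'(t)|\leq\tau\ell,
\end{equation*}
and let $I\in\II_\ell$ contain $t$. By \ref{sep} we have $\delta/K\leq\tau\leq2K$ and $\delta^{1/2}\leq\ell\leq4K$. So each of $\tau$ and $\ell$ takes $O(\log1/\delta)$ values.

Let $E_{ij}(\tau,I)=E_{ji}(\tau,I)$ be the set of points of $S_i\cap S_j$ with label $(\tau,I)$. On $S_i\cap S_j$ we have $|w(t)|\leq2K\delta$, so this set is empty unless $g_i$ and $g_j$ are $(\tau,I)$--tangent. We claim that
\begin{equation}\label{area}
|E_{ij}(\tau,I)|\lesssim\frac{\delta^2}{\tau\ell}.
\end{equation}
If $\tau\ell^2<8K\delta$, this follows from the trivial bound $2K\delta\ell$. Otherwise, the minimality of $\ell$ shows that $|w'(t)|>\tau\ell/2$ at every point of the set. Divide $I\cap[-1,1]$ into four intervals of length at most $\ell/4$. If the set has a point above one of them, then $|w'|>\tau\ell/4$ throughout that interval, because $|w''|\leq\tau$. The part of that interval where $|w|\leq2K\delta$ then has length $\lesssim\delta/(\tau\ell)$, and \eqref{area} follows.

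For each $\tau$, put $n_\tau=K\tau/\delta\geq1$, and call the nonempty sets $J\cap[kn_\tau,(k+2)n_\tau)$, $k\in\ZZ$, the \emph{$\tau$--blocks}. By \ref{sep}, any pair with $\norm{g_i-g_j}\leq\tau$ lies in a common $\tau$--block. Each index lies in two $\tau$--blocks, and each $\tau$--block has $\lesssim\tau/\delta$ elements.

For each $\tau$, each $\ell$ and each $\tau$--block $B$, orient the graphs $G_I(B)$ as in Lemma \ref{orientLemma}. For $I\in\II_\ell$ and $i\in B$, define
\begin{equation*}
\nu=\nu_{\tau,\ell,B,I,i}=\sum_{j\colon i\to j\text{ in }G_I(B)}\chi_{E_{ij}(\tau,I)}.
\end{equation*}
Let $\mu=\sum_j\chi_{S_j}$. Every pair of strips through a point is counted there by at least one $\nu$, so $\mu(\mu-1)\leq2\sum\nu$, where the sum is over all five indices. Each $\nu$ is at most $\mu$. Dividing by $\mu^{1/2}$ at the points where $\mu\geq1$, we get
\begin{equation}\label{pointwise}
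\mu^{3/2}\leq\mu+2\sum\nu^{1/2}.
\end{equation}

The function $\nu$ is supported in the part of $S_i$ above $I$, which has area $\lesssim\delta\ell$. By Cauchy--Schwarz and \eqref{area},
\begin{equation*}
\int\nu^{1/2}\lesssim(\delta\ell)^{1/2}\Big(\deg_I^+(i)\,\frac{\delta^2}{\tau\ell}\Big)^{1/2}=\delta^{3/2}\tau^{-1/2}\deg_I^+(i)^{1/2}.
\end{equation*}
Lemma \ref{orientLemma} and the bound $\#B\lesssim\tau/\delta$ now give
\begin{equation*}
\sum_{I\in\II_\ell}\sum_{i\in B}\int\nu^{1/2}\lesssim\delta^{3/2}\tau^{-1/2}(d\,\#B)^{3/2}\log(1/\delta)\lesssim d^{3/2}\log(1/\delta)\,\delta\,\#B.
\end{equation*}
Sum this over the $\tau$--blocks $B$, and then over the $O((\log1/\delta)^2)$ pairs $(\tau,\ell)$. Since $\int\mu\lesssim\delta\,\#J$, the proposition follows from \eqref{pointwise}.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Smooth Defining Functions}
The bound \eqref{withD} is polynomial in $d$, so the degree of the curves may grow slowly with $1/\delta$. This recovers the main theorem of \cite{ZahlSmooth}. The idea of approximating by polynomials comes from that paper, where it is credited to Guth.

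\begin{theorem}
Let $\Phi$ be smooth and satisfy \eqref{cinematic}. If $U_1$ and $V$ are small enough neighborhoods of $a$ and $b$, then \eqref{epsBound} holds for all $0<\delta<1/2$ and all $f$ supported in $V$.
\end{theorem}
\begin{proof}
The functions $g_j$ chosen in Section \ref{redSec} still satisfy \ref{sep} and \ref{curv}, and they are uniformly bounded in $C^k$ for every $k$. Jackson's theorem \cite[Chapter 1]{Rivlin} says that any $h\in C^k([-2,2])$ is uniformly within $C_kn^{-k}\norm h_{C^k}$ of a polynomial of degree at most $n$. Apply it to $g_j''$ with $k\geq2/\epsilon$, and integrate twice. We obtain polynomials $\tilde g_j$ of degree at most $d\leq C_\epsilon\delta^{-\epsilon/2}$ with $\norm{g_j-\tilde g_j}\leq\delta/(4K^2)$.

By \ref{sep}, this changes each difference $w=g_i-g_j$ by at most $\norm w/(2K)$ in norm. So $\{\tilde g_j\}$ satisfies \ref{sep} and \ref{curv} with constant $3K$. It satisfies \ref{zeros} because $P(t,\tilde g_j,\tilde g_j')$ is a polynomial in $t$ of degree at most $dD$. Thus $\{\tilde g_j\}$ is $(\delta,3K,d)$--admissible, and its strips contain those of $\{g_j\}$. The argument of Section \ref{redSec} gives \eqref{withD}, which implies \eqref{epsBound}.
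\end{proof}

\end{document}
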